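\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts}
\usepackage{enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{lemA}{Lemma A}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\eps{\varepsilon}

\begin{document}

\title[A cube-root law for large deviations of convex hulls]{A cube-root law for large deviations of convex hulls of planar random walks and Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the second term in the logarithmic asymptotics of the probability that the convex hull of an $n$-step planar random walk has area at least $an^2$. This term is of order $n^{1/3}$ rather than $\log n$. Its coefficient is the product of a universal constant, the affine length of the limit shape, and the cube root of the slope of the rate function. The constant is given by the principal eigenvalue of an explicit Feynman--Kac semigroup. The result holds for every genuinely two-dimensional walk with finite Laplace transform, at every point where the rate function is differentiable.

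We also show that the conditioned walk stays at distance of order $n^{1/3}$ from the boundary of its hull, and we find the limit law of this distance, which is universal. For planar Brownian motion we obtain the second terms in the tail of the area and in L\'evy's law of the iterated logarithm for the area.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_k=X_1+\ldots+X_k$ be a random walk in the plane with independent identically distributed increments, and let $A_n$ be the area of the convex hull $C_n:=\conv(0,S_1,\dots,S_n)$. If the increments have finite variance, then $A_n$ is typically of order $n$ or $n^{3/2}$, according as the drift vanishes or not; see Wade and Xu~\cite{WX}. We are interested in the rare event that $A_n$ is of order $n^2$.

This event was studied numerically by Claussen et al.~\cite{CHM}. Akopyan and Vysotsky~\cite{AV} proved that if $X_1$ has finite Laplace transform, then
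\begin{equation}\label{eq: LDP}
\log \P(A_n\ge an^2)=-nJ(a)+o(n)
\end{equation}
at the continuity points of a rate function $J$ given by an isoperimetric problem. They solved this problem for rotationally invariant and for Gaussian increments. Vysotsky~\cite{V} then described the optimal trajectories for all increments that are not supported on a half-plane. The laws of the iterated logarithm for the area, due to L\'evy~\cite{Levy}, Khoshnevisan~\cite{Kh}, and Cygan et al.~\cite{CSSW}, have the same first-order precision. To our knowledge, the order of the remainder in~\eqref{eq: LDP} was not known for any walk, nor for Brownian motion.

For smooth functionals of a trajectory one expects a remainder of order $\log n$, as in the Laplace method; see Bolthausen~\cite{Bolt}. The area of the convex hull behaves differently. We prove that
\begin{equation}\label{eq: intro}
\log \P(A_n\ge an^2)=-nJ(a)+\Lambda\,\Omega(a)\,\bigl(nJ'(a)\bigr)^{1/3}+o(n^{1/3}),
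\end{equation}
where $\Omega(a)$ is the affine length of the limit shape and $\Lambda>0$ is an absolute constant (Theorem~\ref{thm: main}). We need no symmetry, density, or lattice assumptions.

The reason for the new term is as follows. The conditioned walk follows a curve whose radius of curvature is of order $n$. Curvature and diffusive fluctuations balance over $n^{2/3}$ steps, so the walk is separated from the boundary of its hull by pockets of depth $n^{1/3}$. The pockets have total area of order $n^{4/3}$. This area counts towards $A_n$, and each unit of area is worth $J'(a)/n$ in the exponent. The conditioning therefore changes the law of the pockets, and $\Lambda$ is the resulting free energy. We identify the limit law of their depth in Theorem~\ref{thm: rough}.

The exponents $1/3$ and $2/3$ are familiar from the study of droplets conditioned on their \emph{enclosed} area; see Alexander~\cite{Al}, Hammond~\cite{Ham}, Hammond and Peres~\cite{HP}, and D'Alimonte and Panis~\cite{DP}. Those works concern the order of magnitude of the roughness and of the facets. Affine length is known to govern the convex hulls of independent points, by R\'enyi and Sulanke~\cite{RS}. Our proof borrows the idea of summing over polygonal skeletons from the theory of droplets~\cite{DKS, Al, HP}, and it uses the convexification lemma of~\cite{V} and the description of the concave majorant of Brownian motion by Groeneboom~\cite{Gr} and Pitman and Ross~\cite{PR}. To get the exact constant we cut the walk at vertices of its own hull, at a scale slightly larger than $n^{2/3}$, and compare every skeleton with a piecewise parabolic curve. No non-degeneracy of the variational problem is required.

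\medskip
The main results are stated in Section~\ref{sec: results}. In Section~\ref{sec: constant} we solve the one-dimensional Brownian problem that produces $\Lambda$. Section~\ref{sec: proofs} contains the proofs of the main results. A formula for the first variation of the area is proved in the Appendix.

\section{Main results}\label{sec: results}

\subsection{Notation}
We assume throughout that
\begin{equation}\label{eq: H}
K(u):=\log\E e^{u\cdot X_1}<\infty \text{ for all } u\in\R^2, \text{ and } X_1 \text{ is not supported on an affine line.}
\end{equation}
Put $\mu:=\E X_1$ and let $I(v):=\sup_u(u\cdot v-K(u))$. For an absolutely continuous curve $h:[0,1]\to\R^2$, denote by $A(h)$ the area of its convex hull and by $I_C(h):=\int_0^1I(h'(t))dt$ its \emph{energy}. The rate function in~\eqref{eq: LDP} is
\[
J(a):=\min\{I_C(h): h(0)=0,\ A(h)=a\}.
\]
It is finite on an interval and strictly increasing there~\cite{AV}. Denote by $H(a)$ the set of minimizers, called the \emph{optimal trajectories}.

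We say that $a>0$ is \emph{regular} if $J$ is finite near $a$ and differentiable at $a$, and then we put $\lambda:=J'(a)$. By monotonicity, almost every $a$ with $J(a)<\infty$ is regular. The formulas of~\cite{AV} show that every interior point of $\{J<\infty\}$ is regular if $X_1$ is Gaussian or rotationally invariant.

Let $x^\bot$ be the vector $x$ rotated counterclockwise through $\pi/2$, and put $x\wedge y:=x^\bot\cdot y$. We will see in Lemma~\ref{lem: optimal} that for regular $a$, the set $H(a)$ is a compact family of smooth convex arcs with non-vanishing curvature. The \emph{affine length} of such an arc, and its largest value, are
\[
\Omega(h):=\int_0^1|h'(t)\wedge h''(t)|^{1/3}dt,\qquad \Omega(a):=\max_{h\in H(a)}\Omega(h).
\]

Let $\mathsf q(d\ell):=(2\pi\ell)^{-1/2}e^{-\ell/2}d\ell$ be the law of the square of a standard normal variable. Let $(\xi_t)_{t\ge0}$ start at $0$, decrease at unit speed, and jump upwards at unit rate with jump law $\mathsf q$. Define
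\begin{equation}\label{eq: Lambda}
\Lambda:=\frac32+\lim_{t\to\infty}\frac1t\log\E\exp\Bigl(-\frac12\int_0^t\xi_r^2\,dr\Bigr).
\end{equation}
By Proposition~\ref{prop: Z} below, the limit exists and $0<\Lambda\le3/2$.

\subsection{The second term in the large deviations of the area}

\begin{theorem}\label{thm: main}
Assume~\eqref{eq: H} and let $a$ be regular. Then for every $x\in\R$,
\[
\log\P\bigl(A_n\ge an^2+xn^{4/3}\bigr)=-nJ(a)+\bigl(\Lambda\lambda^{1/3}\Omega(a)-\lambda x\bigr)n^{1/3}+o(n^{1/3}).
\]
\end{theorem}

For example, let $X_1$ be rotationally invariant, so that $I(v)=I_0(|v|)$. By~\cite{AV}, the optimal trajectories are half-circles of length $r:=\sqrt{2\pi a}$, and $J(a)=I_0(r)$. Hence
\begin{equation}\label{eq: radial}
\log\P(A_n\ge an^2)=-nI_0(r)+\Lambda\bigl(\pi^2rI_0'(r)\,n\bigr)^{1/3}+o(n^{1/3}).
\end{equation}

\subsection{Roughness of the conditioned walk}
Consider the Feynman--Kac semigroup
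\[
\mathcal P_tf(x):=\E\Bigl[f(x+\xi_t)\exp\Bigl(-\frac12\int_0^t(x+\xi_r)^2dr\Bigr)\Bigr]
\]
on the space $C_0(\R)$ of continuous functions vanishing at infinity. We will show that it has a strictly positive principal eigenfunction $\psi$ and a finite principal eigenmeasure $\psi^*$. If they are normalized by $\int\psi\,d\psi^*=1$, then
\begin{equation}\label{eq: L}
\P(L\in d\ell):=\ell\,\mathsf q(d\ell)\int_\R\psi(x+\ell)\,\psi^*(dx)
\end{equation}
is a probability law. Put $D:=\sqrt L\,\mathbf e(U)$, where $\mathbf e$ is a standard Brownian excursion, $U$ is uniform on $[0,1]$, and $L,\mathbf e,U$ are independent.

Let $h_n$ be a measurably chosen point of $H(a)$ that is nearest, in the uniform norm, to the linear interpolation of $k/n\mapsto S_k/n$. Let $\kappa_n(t)>0$ be the curvature of $h_n$ at time $t$.

\begin{theorem}\label{thm: rough}
Assume~\eqref{eq: H} and let $a$ be regular. Put
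\[
D_{n,k}:=\lambda^{2/3}\bigl(n\kappa_n(k/n)\bigr)^{-1/3}\dist(S_k,\partial C_n).
\]
Then for every bounded continuous function $\varphi$,
\[
\frac1n\sum_{k=1}^n\varphi(D_{n,k})\to\E\varphi(D)\qquad\text{and}\qquad\Omega(h_n)\to\Omega(a)
\]
in probability under the conditional laws $\P(\,\cdot\,|\,A_n\ge an^2)$.
\end{theorem}

Thus the law of the depth does not depend on the walk. Moreover, if there are several limit shapes, then the walk chooses among those of the largest affine length.

\subsection{Convex hulls of Brownian motion}
Let $\mathsf A_t$ be the area of the convex hull of a standard planar Brownian motion run for time $t$.

\begin{cor}\label{cor: BM}
We have
\begin{equation}\label{eq: BM}
\log\P(\mathsf A_1\ge a)=-\pi a+\pi\Lambda(2a)^{1/3}+o(a^{1/3}),\qquad a\to\infty,
\end{equation}
and
\begin{equation}\label{eq: LIL}
\limsup_{t\to\infty}\frac{\pi\mathsf A_t/t-\log\log t}{(\log\log t)^{1/3}}=(2\pi^2)^{1/3}\Lambda\quad\text{a.s.}
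\end{equation}
\end{cor}

For comparison, L\'evy's signed area has density $1/\cosh(\pi a)$. Its tail has the same exponential rate as~\eqref{eq: BM} but no cube-root term. Equality~\eqref{eq: LIL} refines the law $\limsup\mathsf A_t/(t\log\log t)=1/\pi$ of~\cite{Levy}.

\subsection{Further questions}
We do not know a closed form for $\Lambda$, and we do not treat the non-regular values of $a$, if there are any. Our results are confined to the plane. For the volume in higher dimensions, already the first-order term depends on the open isoperimetric problem discussed in~\cite{AV}, on which we make no progress here.

\section{Properties of the constant $\Lambda$}\label{sec: constant}

For a continuous function $f$ on $[0,T]$, denote by $\hat f$ its least concave majorant and by
\[
M(f):=\int_0^T\hat f(t)\,dt-\frac T2\bigl(f(0)+f(T)\bigr)\ge0
\]
the area between the majorant and its chord. Neither $M(f)$ nor $\hat f-f$ changes when an affine function is added to $f$. Let $B$ be a standard Brownian motion on $[0,T]$, put $M_T:=M(B)$, and define
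\[
Z_\varphi(T):=e^{-T^3/24}\,\E\exp\Bigl(M_T+\int_0^T\varphi(\hat B_t-B_t)\,dt\Bigr).
\]

\begin{prop}\label{prop: Z}
\begin{enumerate}[a)]
\item The limit in~\eqref{eq: Lambda} exists, $0<\Lambda\le3/2$, and $T^{-1}\log Z_0(T)\to\Lambda$ as $T\to\infty$.
\item The objects $\psi$ and $\psi^*$ exist, and~\eqref{eq: L} is a probability law.
\item For every bounded Lipschitz function $\varphi$ there are $C,\beta_0>0$ such that
\[
Z_{\beta\varphi}(T)\le C\exp\bigl((\Lambda+\beta\,\E\varphi(D)+C\beta^2)T\bigr),\qquad T>0,\ |\beta|\le\beta_0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1--3 we assume that $|\varphi|\le1/4$ and that $\varphi$ is $1$-Lipschitz.

1. \emph{Two formulas for $Z_\varphi$.} We have $M_T=\int_0^T(\hat B-B)dt+\int_0^T(T/2-t)dB_t$. By the Cameron--Martin formula,
\[
Z_\varphi(T)=\E\exp\int_0^T\bigl(w+\varphi(w)\bigr)dt,\quad\text{where } w:=\hat f-f,\ f(t):=B_t-t^2/2.
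\]
The integrand increases with $w$, and $w$ can only increase when the time interval is enlarged. Hence
\begin{equation}\label{eq: monotone}
Z_\varphi(T)\le e^{1/4}Z_\varphi(T'),\qquad T\le T'\le T+1.
\end{equation}
For the same reason, and by independence of increments, $Z_0(T+T')\ge Z_0(T)Z_0(T')$. Since $Z_0>1$, the limit of $T^{-1}\log Z_0(T)$ exists in $(0,\infty]$.

Next, $B_T$ is independent of the Brownian bridge and $\E e^{-TB_T/2}=e^{T^3/8}$. Writing $\sigma:=-\hat B'$ and integrating by parts, we get
\begin{equation}\label{eq: Z slopes}
Z_\varphi(T)=\E\exp\int_0^T\bigl(t\sigma(t)-t^2/2+\varphi(\hat B_t-B_t)\bigr)dt.
\end{equation}

2. \emph{Reduction to a semigroup.} Run $B$ up to an independent exponential time $\mathsf T$ of rate $1/2$. By~\cite[Theorem~1]{PR} and scaling, the pairs $(\sigma,\ell)$ of negated slopes and durations of the faces of $\hat B$ form a Poisson process with intensity $e^{-\sigma^2\ell/2}d\sigma\,\mathsf q(d\ell)$. Given $\hat B$, the pieces of $\hat B-B$ over the faces are independent Brownian excursions~\cite{Gr, PR}. So the $\varphi$-term in~\eqref{eq: Z slopes} contributes to each face the factor
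\[
\chi_\varphi(\ell):=\E\exp\Bigl(\ell\int_0^1\varphi\bigl(\sqrt\ell\,\mathbf e(t)\bigr)dt\Bigr)\le e^{\ell/4}.
\]

Fix $S\ge1$. Let $\tau(r)$ be the total duration of the faces with $\sigma\le r$, and put $x(r):=\tau(r)-r$. Split the faces into three independent groups, with $\sigma\le0$, $0<\sigma\le S$, and $\sigma>S$. Change the intensity of the last two groups to $e^{-(\sigma-S)_+^2\ell/2}d\sigma\,\mathsf q(d\ell)$. Since $\int e^{-\sigma^2\ell/2}\mathsf q(d\ell)=(1+\sigma^2)^{-1/2}$, this adds total mass $S$ to the intensity. Hence the old law has density
\[
e^S\exp\Bigl(-\frac12\int_{\tau(0)}^{\mathsf T}\bigl(\sigma^2-(\sigma-S)_+^2\bigr)dt\Bigr)
\]
with respect to the new one. Under the new law, $(x(r)-x(0))_{0\le r\le S}$ is a copy of $\xi$, and the first group and the third group (with $\sigma$ shifted by $S$) have laws that do not depend on $S$.

Summing the jumps of $x(r)^3/3$ gives
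\[
\int_{\tau(0)}^{\tau(S)}(t-\sigma(t))^2dt=\frac{x(S)^3-x(0)^3}{3}+\int_0^Sx(r)^2dr.
\]
Therefore,
\begin{multline*}
\int_0^{\mathsf T}\Bigl(t\sigma-\frac{t^2}2\Bigr)dt-\frac12\int_{\tau(0)}^{\mathsf T}\bigl(\sigma^2-(\sigma-S)_+^2\bigr)dt\\
=\int_0^{\tau(0)}t\sigma\,dt-\frac12\int_0^Sx(r)^2dr+\int_{\tau(S)}^{\mathsf T}(t-S)(\sigma-S)\,dt-\frac{(\mathsf T-S)^3}{6}.
\end{multline*}
Restrict to the event $S-1\le\mathsf T\le S$. On this event, the first and the third integrals on the right are non-positive and the last term is bounded. Let $\mathcal P_t^\varphi$ be defined as $\mathcal P_t$ with an extra factor $\chi_\varphi(\ell)$ for each jump $\ell$ of $\xi$. Averaging over the three groups, we obtain, up to factors bounded above and below by absolute constants,
\begin{equation}\label{eq: FK}
\int_{S-1}^SZ_\varphi(T)\,dT\asymp e^{3S/2}\int_\R\mathcal P_S^\varphi g\,d\mathsf m.
\end{equation}
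Here $\mathsf m$ is the law of $x(0)$ weighted by the contribution of the first group. The function $g(x)$ is the expected contribution of the third group, including the indicator of $S-1\le\mathsf T\le S$, given $x(S)=x$. Neither $\mathsf m$ nor $g$ depends on $S$. The total durations of these two groups are each distributed as $\tau(0)$, which is dominated by an exponential variable of rate $1/2$. Hence $0<\mathsf m(\R)\le2$ and $g\le2$, and $g$ is bounded away from zero on $[-1,-1/2]$.

3. \emph{The principal eigenvalue.} The semigroup $\mathcal P^\varphi_t$ on $C_0(\R)$ is the perturbation of
\[
\mathcal U_tf(x):=\exp\Bigl(-t-\frac12\int_0^t(x-r)^2dr\Bigr)f(x-t)
\]
by the bounded operator $\mathcal G_\varphi f(x):=\int f(x+\ell)\chi_\varphi(\ell)\,\mathsf q(d\ell)$. Thus
\[
\mathcal P_t^\varphi=\mathcal U_t+\int_0^t\mathcal U_{t-r}\mathcal G_\varphi\mathcal P_r^\varphi\,dr.
\]
For any $\delta>0$, the functions $\mathcal U_{t-r}\mathcal G_\varphi\mathcal P_r^\varphi f$ with $\|f\|_\infty\le1$ and $r\le t-\delta$ are equicontinuous and vanish at infinity uniformly. So the integral is a compact operator. Also, $\|\mathcal U_t\|\le e^{-t^3/24}$. The growth bound $\omega_\varphi:=\lim t^{-1}\log\|\mathcal P_t^\varphi\|$ is finite, by~\eqref{eq: FK} and $Z_\varphi(T)\ge e^{-T/4}$. Hence the semigroup $e^{-\omega_\varphi t}\mathcal P_t^\varphi$ is quasi-compact. It is also positive and irreducible, since $\xi$ can reach any open set.

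The Perron--Frobenius theorem for such semigroups~\cite[Section~VI.3]{EN} states that $e^{-\omega_\varphi t}\mathcal P_t^\varphi$ converges in operator norm, exponentially fast, to a projection $f\mapsto\psi_\varphi\int f\,d\psi_\varphi^*$, where $\psi_\varphi$ is strictly positive and $\psi_\varphi^*$ is a finite positive measure of full support. Together with~\eqref{eq: monotone} and~\eqref{eq: FK}, this gives
\begin{equation}\label{eq: growth}
Z_\varphi(T)\le Ce^{3T/2}\|\mathcal P_{T+1}^\varphi\|,\qquad\lim_{T\to\infty}\frac1T\log Z_\varphi(T)=\frac32+\omega_\varphi.
\end{equation}
It also shows that the limit in~\eqref{eq: Lambda} exists and equals $\omega_0\le0$. This proves Part~a).

4. \emph{Perturbation.} Let $\varphi$ be any bounded Lipschitz function. The operators $\mathcal G_{\beta\varphi}$, and hence $\mathcal P_1^{\beta\varphi}$, are norm-analytic in $\beta$ near $0$. The eigenvalue $e^{\omega_0}$ of $\mathcal P_1$ is simple, and the rest of the spectrum lies in a smaller disc. By analytic perturbation theory~\cite[Chapter~VII]{Kato}, $\omega_{\beta\varphi}$ is analytic near $0$, we have $\|\mathcal P_t^{\beta\varphi}\|\le Ce^{\omega_{\beta\varphi}t}$ uniformly in small $\beta$, and
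\[
\frac{d}{d\beta}\,\omega_{\beta\varphi}\Big|_{\beta=0}=\iint\psi(x+\ell)\,\ell\,\E\varphi\bigl(\sqrt\ell\,\mathbf e(U)\bigr)\,\mathsf q(d\ell)\,\psi^*(dx),
\]
where $\psi:=\psi_0$ and $\psi^*:=\psi_0^*$. For $\varphi\equiv1$ we have $Z_{\beta\varphi}(T)=e^{\beta T}Z_0(T)$, so this derivative equals $1$ by~\eqref{eq: growth}. This proves Part~b). In general the derivative is $\E\varphi(D)$, and Part~c) follows from~\eqref{eq: growth}.
\end{proof}

\section{Proofs of the main results}\label{sec: proofs}

Fix a regular $a$ and a real $x$, and put $E_n:=\{A_n\ge an^2+xn^{4/3}\}$. Positive constants $c,C$ may change from line to line. They do not depend on $n$. In Sections~\ref{sec: lower}--\ref{sec: rough} they also do not depend on the auxiliary parameters $T$ and $\eps$, and all estimates hold for $n$ large enough given these parameters. We write $\|\cdot\|$ for the uniform norm and put $J:=0$ on $(-\infty,0)$.

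\subsection{Basic facts}\label{sec: facts} ~

$\bullet$ The function $I$ is strictly convex on its effective domain, $I(v)/|v|\to\infty$ as $|v|\to\infty$, and $I_C$ has compact sub-level sets among curves starting at $0$; see~\cite{AV}. On the interior $\mathcal D$ of $\conv(\supp X_1)$, the function $I$ is smooth and $\nabla I$ is the inverse of $\nabla K$. For $v\in\mathcal D$, tilting the law of $X_1$ by $e^{\nabla I(v)\cdot X_1}$ gives a law with mean $v$ and covariance $\Sigma(v):=(\nabla^2I(v))^{-1}$. Put
\[
s(v):=\bigl(v^\bot\cdot\Sigma(v)v^\bot\bigr)^{1/2}.
\]

$\bullet$ \emph{Chernoff's bound}: for a compact convex set $F$,
\begin{equation}\label{eq: Chernoff}
\P(S_\ell\in F)\le\exp\bigl(-\ell\min_{z\in F}I(z/\ell)\bigr).
\end{equation}

$\bullet$ \emph{Convexification}~\cite[Lemma~1]{V}. Call a curve \emph{convex} if it lies on the boundary of a convex set and is injective, except that it may be closed. Let $\tilde A(h):=\frac12\int_0^1h\wedge h'\,dt$ be the signed area of a curve starting at $0$; for convex curves $|\tilde A|=A$. If $A(h)>0$ and $I_C(h)<\infty$, then there is a convex curve $g$ with
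\[
A(g)\ge\max\bigl(A(h),|\tilde A(h)|\bigr),\qquad I_C(g)\le I_C(h).
\]
If $h$ is affine and non-constant on some interval, then $g$ can be chosen with the same property.

$\bullet$ \emph{Strong approximation} (Sakhanenko~\cite{Sa}). Let $Y_1,\dots,Y_\ell$ be independent centred variables such that $\delta\,\E|Y_i|^3e^{\delta|Y_i|}\le\E Y_i^2$ for some $\delta>0$. They can be coupled with independent centred normal variables of the same variances so that the largest difference $\Delta$ of the partial sums satisfies $\E e^{c\delta\Delta}\le1+\delta(\sum_i\E Y_i^2)^{1/2}$, where $c$ is an absolute constant.

$\bullet$ By Steiner's formula, moving the points of a set of diameter $R$ by at most $r$ changes the area of its convex hull by $O(Rr+r^2)$.

\subsection{The optimal trajectories}

The next lemma is proved in~\cite{V} for increments that are not supported on a half-plane. At a regular point there is a short proof along the same lines that needs only~\eqref{eq: H}.

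\begin{lem}\label{lem: optimal}
We have $\lambda>0$. Every $h\in H(a)$ is a smooth convex curve with $h(1)\ne0$, and it meets the chord $[0,h(1)]$ transversally. For one choice of sign,
\begin{equation}\label{eq: EL}
h'=\nabla K(u),\quad\text{where } u:=\pm\lambda\bigl(h-h(1)/2\bigr)^\bot,\qquad\text{and}\qquad\pm h'\wedge h''=\lambda s(h')^2>0.
\end{equation}
Moreover, $K(u(t))$ is a positive constant.
\end{lem}

\begin{proof}
First let $h\in H(a)$ be convex, say with $\tilde A(h)=a$. Let $t$ be a Lebesgue point of $h'$ and $I(h')$, and let $I(v)<\infty$. Replace $h'$ by $v$ on $[t,t+\tau]$. Up to $o(\tau)$, this changes the energy by $\tau(I(v)-I(h'(t)))$ and the signed area by $\tau(h(t)-h(1)/2)\wedge(v-h'(t))$. The new curve satisfies $I_C\ge J(\tilde A)$ by convexification. Hence $I(v)-I(h'(t))\ge u(t)\cdot(v-h'(t))$ for all $v$, that is, $h'(t)=\nabla K(u(t))$.

If $\lambda=0$, then $h'\equiv\mu$ and $A(h)=0$, which is false. So $\lambda>0$ and $u'=\lambda\nabla K(u)^\bot$. Thus $h$ is smooth, $K(u)$ is constant, and $h'$ never vanishes, by uniqueness for this differential equation. Also $h''=\lambda\Sigma(h')(h')^\bot$, which gives the last formula in~\eqref{eq: EL}. If $h(1)=0$, then $h'(0)=\mu$. The same would hold for all cyclic shifts of $h$, giving $h'\equiv\mu$ again. So $u(1)=-u(0)\ne0$, and $K(u)>K(0)=0$ by strict convexity of $K$. The chord is transversal because $h$ is similar to an arc of a level curve of $K$.

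Now let $h\in H(a)$ be arbitrary. Its convexification is a convex minimizer. Hence no minimizer is affine and non-constant on an interval. Call a time interval \emph{redundant} if cutting it out, and joining the remaining pieces of the curve, does not decrease the area. A minimizer has no redundant intervals. Indeed, if $\mu\ne0$, we could use the time saved to append a segment of velocity $\mu$, getting a minimizer with an affine piece. If $\mu=0$, we could slow the curve down and strictly decrease its energy. In particular, $h$ is constant on no interval.

By strict convexity of $I$, the curve $h$ is affine on any interval that it spends in the interior of its hull. Therefore $h$ stays on the boundary. Consider its continuous arc length coordinate along the boundary. This coordinate is extremal at times $0$ and $1$, as otherwise an initial or a final interval is redundant. It takes no value twice, as otherwise the interval in between is redundant. For the same reason it makes at most one turn. So $h$ is convex.
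\end{proof}

The set $H(a)$ is compact, and by~\eqref{eq: EL}, uniform convergence in $H(a)$ implies convergence of all derivatives. So all estimates below are uniform over $H(a)$. The curves with the minus sign in~\eqref{eq: EL} are treated by reflecting the plane. We therefore give all arguments for the plus sign, that is, for counterclockwise curves.

The following lemma controls a nearly optimal curve on time intervals as short as its excess energy.

\begin{lem}\label{lem: stability}
For every $\eps>0$ there are $C_\eps,\eta_0>0$ with the following property. Suppose that $0<\eta\le\eta_0$, $g(0)=0$, $I_C(g)\le J(a)+\eta$, and $A(g)\ge a-\eta$. If $h\in H(a)$ satisfies $\|g-h\|\le\dist(g,H(a))+\eta$, then
\[
|(g-h)(t')-(g-h)(t)|\le\eps(t'-t)+C_\eps\eta,\qquad0\le t\le t'\le1.
\]
\end{lem}

\begin{proof}
Suppose that the inequality fails along a sequence with $\eta\to0$ and with constants $C_\eps\to\infty$; we omit the index. By compactness we may assume that $g$ and the chosen minimizers converge to a common limit in $H(a)$, which we now denote by $h$. The offending intervals $[t,t']$ then have vanishing length, and we may assume that they shrink to a point $t_*$. Put $v:=h'(t_*)$ and $\rho:=\int_t^{t'}|g'-v|$. Then
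\begin{equation}\label{eq: rho}
\rho\ge\eps(t'-t)/2+C_\eps\eta,
\end{equation}
and $\rho\to0$ because $I$ is superlinear.

Put $\mathcal L:=I_C-\lambda A$. We have $\mathcal L(g)\le J(a)-\lambda a+C\eta$, and $A(g)=a+O(\eta)$ since $\lambda>0$. If $\|\bar g-g\|=O(r)$ with $r\to0$, then $A(\bar g)=a+O(\eta+r)$. Since $I_C(\bar g)\ge J(A(\bar g))$ and $J'(a)=\lambda$, we get
\begin{equation}\label{eq: almost min}
\mathcal L(\bar g)-\mathcal L(g)\ge-C\eta-o(r).
\end{equation}

By Lemma~A in the Appendix, the hull of $g$ has an edge $[g(\tau_0),g(\tau_1)]$ with $\tau_0\to0$ and $\tau_1\to1$. Put $r:=\int_0^{\tau_0}(1+|g'|)$. Let $\bar g$ coincide with $g$ on $[\tau_0,1]$ and have velocity $h'(0)$ on $[0,\tau_0]$. Lemma~A with $z_0=-\tau_0h'(0)$ and $z_1=0$ gives $\lambda(A(\bar g)-A(g))\ge\tau_0\,u(0)\cdot h'(0)-o(r)$. Since $u(0)\cdot h'(0)-I(h'(0))=K(u(0))>0$,
\[
\mathcal L(\bar g)-\mathcal L(g)\le-\int_0^{\tau_0}\bigl(K(u(0))+I(g')\bigr)dt+o(r)\le-cr.
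\]
Hence $r=O(\eta)$ by~\eqref{eq: almost min}. The same holds for $[\tau_1,1]$. So we may intersect $[t,t']$ with $[\tau_0,\tau_1]$, and~\eqref{eq: rho} still holds with constants $C_\eps\to\infty$.

Now obtain $\bar g$ from $g$ by replacing $g'$ with $v$ on $[t,t']$. This translates the rest of the curve by $z:=\int_t^{t'}(v-g')$. Lemma~A with $z_0=0$ and $z_1=z$ gives $\lambda(A(\bar g)-A(g))\ge u(t_*)\cdot z-o(\rho)$. Therefore,
\[
\mathcal L(\bar g)-\mathcal L(g)\le-\int_t^{t'}\bigl(I(g')-I(v)-\nabla I(v)\cdot(g'-v)\bigr)+o(\rho).
\]
The integrand is non-negative. By strict convexity it is at least $c_\eps|g'-v|$ when $|g'-v|\ge\eps/4$, for some $c_\eps>0$. By~\eqref{eq: rho}, the integral is at least $c_\eps\rho/2$. This contradicts~\eqref{eq: almost min}, since $\rho/\eta\to\infty$.
\end{proof}

\subsection{The lower bound}\label{sec: lower}

\begin{proof}[\bf Proof of the lower bound in Theorem~\ref{thm: main}.]
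Fix a large $T$. We have $\E e^{M_T}=1+\int_0^\infty e^z\P(M_T>z)dz$. Since $M_T$ is at most $T$ times the maximum of the Brownian bridge, $\P(M_T>z)\le e^{-2z^2/T^3}$. So the integral over $z>T^3$ is at most $1$, and there is a $z_T\ge0$ such that
\begin{equation}\label{eq: zT}
z_T+\log\P(M_T>z_T)\ge T^3/24+\log Z_0(T)-C\log T.
\end{equation}

Take $h\in H(a)$ with $\Omega(h)=\Omega(a)$. By~\eqref{eq: EL},
\[
c_h:=\lambda^{1/3}\Omega(a)=\int_0^1\bigl(\lambda s(h')\bigr)^{2/3}dt.
\]
Divide this integral into $N:=\lfloor c_hn^{1/3}/T\rfloor$ equal parts, and round the division points to $t_q/n$ with integers $0=t_0<\dots<t_N=n$. Put $\ell_q:=t_q-t_{q-1}$ and $f:=(1+pn^{-2/3})h$, where the real number $p$ will be chosen independently of $n$. Let $\Pi$ be the convex polygon with vertices $nf(t_q/n)$, and let $\ell_qv_q$ be its $q$-th edge. Uniformly in $q$,
\[
\bigl(\lambda s(v_q)/n\bigr)^{2/3}\ell_q\to T.
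\]
From~\eqref{eq: EL} we have $\int_0^1u\cdot h'\,dt=2\lambda a$ and $h''\cdot\nabla^2I(h')h''=\lambda^2s(h')^2$. Taylor's formula now gives
\begin{align}
\sum_q\ell_qI(v_q)&=nJ(a)+2\lambda ap\,n^{1/3}-NT^3/24+o(n^{1/3}),\label{eq: cost Pi}\\
A(\Pi)&=an^2+2ap\,n^{4/3}-\frac n\lambda\cdot\frac{NT^3}{12}+o(n^{4/3}),\label{eq: area Pi}
\end{align}
where $A(\Pi)$ is the area of $\Pi$.

Let $\Q$ be the law under which the increments in the $q$-th block $(t_{q-1},t_q]$ are tilted to have mean $v_q$. Put $W_k:=S_k-\E_\Q S_k$, and let $W^\circ$ be $W$ minus its linear interpolation between the times $t_q$. Let $y_q$ be the linear interpolation of $W_k^\circ\wedge v_q$ on the $q$-th block. Thus $y_q/|v_q|$ is the outward normal component of $W^\circ$. Consider the events
\[
F_q:=\Bigl\{|W_{t_q}|<n^{1/3}/T,\ \ \max_{t_{q-1}\le k\le t_q}|W_k^\circ|\le n^{0.4},\ \ M(y_q)>nz_T/\lambda\Bigr\}.
\]
The tilts range over a compact set, so Donsker's theorem applies uniformly in $q$. By scaling, $\lambda M(y_q)/n$ converges in law to $M_T$. A Brownian bridge is independent of the endpoint, and the limiting endpoint has covariance of order $T$ in units of $n^{2/3}$. Hence
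\[
\Q(F_q\,|\,F_1\cap\dots\cap F_{q-1})\ge cT^{-3}\,\P(M_T>z_T).
\]

Suppose that all the $F_q$ occur. The sequence $\nabla I(v_q)$ has bounded variation, so summation by parts gives
\[
\log\frac{d\P}{d\Q}=-\sum_q\ell_qI(v_q)-\sum_q\nabla I(v_q)\cdot(W_{t_q}-W_{t_{q-1}})\ge-\sum_q\ell_qI(v_q)-Cn^{1/3}/T.
\]
The points $\E_\Q S_k+W_k^\circ$ are within distance $n^{1/3}/T$ of $S_k$, and they include the vertices of $\Pi$. Their hull covers area at least $M(y_q)-2n^{0.8}$ in the half-strip erected outwards on the $q$-th edge of $\Pi$. Here the error accounts for the tangential component of $W^\circ$, which moves the ends of each section parallel to the edge by at most $n^{0.4}$. These half-strips have disjoint interiors. Therefore,
\[
A_n\ge A(\Pi)+Nnz_T/\lambda-Cn^{4/3}/T.
\]

By~\eqref{eq: area Pi}, the event $E_n$ occurs if we choose $p$ by
\[
2\lambda ap=\lambda x-\frac{c_h}{T}\Bigl(z_T-\frac{T^3}{12}\Bigr)+\frac CT
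\]
with $C$ large enough. Using~\eqref{eq: cost Pi} and then~\eqref{eq: zT}, we get
\begin{align*}
\liminf_{n\to\infty}\frac{\log\P(E_n)+nJ(a)}{n^{1/3}}&\ge-\lambda x+\frac{c_h}T\Bigl(z_T-\frac{T^3}{24}+\log\P(M_T>z_T)-C\log T\Bigr)\\
&\ge-\lambda x+\frac{c_h}T\bigl(\log Z_0(T)-C\log T\bigr).
\end{align*}
It remains to let $T\to\infty$ and apply Proposition~\ref{prop: Z}.a).
\end{proof}

\subsection{The upper bound}\label{sec: upper}

Fix a small $\eps>0$. We use three time scales,
\[
m:=n^{0.55},\qquad d:=n^{0.6},\qquad b:=n^{0.7}.
\]
Let $G_n$ be the event that
\[
\bigl|S_j-S_i-n\bigl(h_n(j/n)-h_n(i/n)\bigr)\bigr|\le\eps(j-i+m),\qquad0\le i\le j\le n.
\]

\begin{lem}\label{lem: good}
We have $\P(E_n\setminus G_n)\le\exp(-nJ(a)-n^{0.52})$.
\end{lem}

\begin{proof}
For large $C$, the event $\sum_{k\le n}|X_k|>Cn$ has probability at most $e^{-n(J(a)+1)}$, and we discard it. Starting from time $0$, record the successive times at which the walk is first at distance at least $\sqrt n$ from its previously recorded position. Add the times immediately preceding these, and the time $n$. This gives at most $C\sqrt n$ times. Classify the trajectories by these times and by the unit lattice squares that contain the increments between them. There are at most $e^{C\sqrt n\log n}$ classes.

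For a given class, choose in each closed square the point that attains the minimum in~\eqref{eq: Chernoff}. Let $t\mapsto ng(t/n)$ be the piecewise linear curve with these increments. Then the class has probability at most $e^{-nI_C(g)}$, and its trajectories satisfy $|S_k-ng(k/n)|\le C\sqrt n$ for all $k$.

Put $\eta:=n^{-0.47}$. The classes with $I_C(g)>J(a)+\eta$ have total probability at most $\exp(-nJ(a)-n^{0.53}/2)$. For a trajectory from $E_n$ in any other class, Lemma~\ref{lem: stability} applies to $g$ and $h_n$. It shows that $G_n$ occurs, because $n\eta=o(m)$.
\end{proof}

Next we estimate one block of the walk. Fix a compact set $V\subset\mathcal D\setminus\{0\}$ that contains a neighbourhood of the velocities of all optimal trajectories. Fix also a bounded Lipschitz function $\varphi$ with $\E\varphi(D)=0$; it is needed only for Theorem~\ref{thm: rough}. Given $v\in V$, an integer $\ell\le3b$, and $0\le\theta\le(\lambda+1)/n$, put
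\[
W_k:=S_k-kv,\quad y_k:=W_k\wedge v\quad(0\le k\le\ell),\qquad s:=s(v),\qquad\gamma:=(\theta s)^{2/3}.
\]
We interpolate $y$ linearly. Define
\[
\Phi:=\gamma\sum_{k=1}^\ell\varphi\bigl(\gamma^{1/2}(\hat y_k-y_k)/s\bigr)\ \text{ if }\|W\|\le n^{0.45},\qquad\Phi:=\gamma\ell\|\varphi\|\ \text{ otherwise.}
\]

\begin{lem}\label{lem: block}
Uniformly in the above parameters and in $|\beta|\le\beta_0$,
\[
\E\Bigl[e^{\theta M(y)+2\theta\|W\|^2+\beta\Phi};\,|W_\ell|\le2,\,\|W\|\le\ell\Bigr]\le C\exp\Bigl(-\ell I(v)+\frac{\theta^2s^2\ell^3}{24}+(\Lambda+C\beta^2)\gamma\ell\Bigr).
\]
\end{lem}

\begin{proof}
Tilt the increments to have mean $v$, and call the new law $\Q$. On $\{|W_\ell|\le2\}$ we have $d\P/d\Q\le Ce^{-\ell I(v)}$. After extracting this factor we drop the condition on $W_\ell$. Under $\Q$, the process $y$ is a centred random walk with variance $s^2$ per step.

On $\{\|W\|\le\ell\}$, the exponent on the left is at most $Cn^{-0.3}\|W\|+Cn^{1/30}$. Doob's inequality gives
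\[
\Q(\|W\|\ge w)\le Ce^{-cw^2/\ell}\le Ce^{-cn^{-0.25}w},\qquad n^{0.45}\le w\le\ell.
\]
So the event $\|W\|>n^{0.45}$ contributes $o(1)$.

By strong approximation, there is a Brownian motion $B$ on $[0,\ell]$ such that $|y_k-sB_t|\le n^{0.3}$ whenever $|t-k|\le1$, outside an event of probability $e^{-cn^{0.3}}$. When $\|W\|\le n^{0.45}$ the exponent is at most $Cn^{0.15}$, so this exceptional event also contributes $o(1)$. On its complement we replace $y$ by $sB$ and the sum in $\Phi$ by an integral, and we drop the term $2\theta\|W\|^2$. This changes the exponent by $O(1)$, since $\theta\ell n^{0.3}=O(1)$. By scaling, the resulting expectation is at most $e^{T^3/24}Z_{\beta\varphi}(T)$ with $T=\gamma\ell$. It remains to apply Proposition~\ref{prop: Z}.c).
\end{proof}

\begin{proof}[\bf Proof of the upper bound in Theorem~\ref{thm: main}.]
By Lemma~\ref{lem: good}, it suffices to consider the event $E_n\cap G_n$.

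1. \emph{The vertices are almost ordered in time.} Let $O$ be the centroid of the hull of $nh_n$. The polar angle of $nh_n(t)$ about $O$ has derivative between $c$ and $C$, and it increases in total by at most $2\pi-c$. If $\eps$ is small, then on $G_n$ the point $O$ is interior to $C_n$, the polar angles $\Theta_k$ of the points $S_k$ lie in an interval of length less than $2\pi$, and
\begin{equation}\label{eq: angles}
\Theta_j-\Theta_i\ge c(j-i)/n\quad\text{whenever } j-i\ge m.
\end{equation}
Assign to each vertex of $C_n$ the time of its first visit, and list the vertices by increasing angle. This is their counterclockwise order. By~\eqref{eq: angles},
\begin{equation}\label{eq: order}
\text{if a vertex with time } i \text{ precedes a vertex with time } j, \text{ then } j>i-m.
\end{equation}

2. \emph{Marks and blocks.} Break the list wherever the time increases by more than $b$ from one vertex to the next. This splits it into \emph{runs}. Mark the first and the last vertex of each run. Call a run \emph{short} if the time of its last vertex exceeds that of its first vertex by less than $d$.

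In each of the other runs, mark further vertices as follows. Suppose that the latest mark has time $i$ and the last vertex of the run has time $j$. If $j-i\le3b$, stop. Otherwise mark the next vertex whose time is at least $i+b$; this time is at most $i+2b$. Repeat. In this way the run is cut into \emph{arcs}. An arc from $S_i$ to $S_j$ has $d\le j-i\le3b$, and we call $[i,j]$ its \emph{block}.

By~\eqref{eq: order}, there are at most $Cn/b=Cn^{0.3}$ marks, and the vertices of an arc with block $[i,j]$ have times in $(i-m,j+m)$. The mark following $S_j$, if any, has time at least $j+d$, and the mark preceding $S_i$, if any, has time at most $i-d$. So by~\eqref{eq: order} again, no marked time lies strictly inside a block. In particular, the blocks do not overlap.

Classify the trajectories from $E_n\cap G_n$ by the marked times, the blocks, and the unit lattice squares that contain the increments between consecutive marked times (with $0$ and $n$ adjoined). There are at most $\exp(Cn^{0.3}\log n)=\exp(o(n^{1/3}))$ classes. Fix a non-empty class and a representative trajectory $S^*$ in it. Let $\ell_q$ be the length of the $q$-th block and let $\ell_qv_q$ be the increment of $S^*$ over this block. For every trajectory in the class, $v_q$ is within $C\eps$ of the velocity of $h_n$ on the block. So $v_q\in V$. Define $W_q,y_q,s_q$, and later $\gamma_q$ and $\Phi_q$, as before Lemma~\ref{lem: block}, from $v_q$ and the increments in the $q$-th block. Then $\|W_q\|\le\ell_q$, and the last value of $W_q$ has norm at most $2$.

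3. \emph{The area.} The hull $C_n$ consists of the polygon $\Pi$ spanned by the marks and of the caps cut off by the edges of $\Pi$. For each cap, let $\alpha$ be the sum of the exterior angles of $C_n$ at its unmarked vertices. These numbers add up to at most $2\pi$. A point of the cap at distance $r$ from an endpoint of its base is within distance $Cr\alpha$ of the base. Hence the cap of a short run has area at most $Cd^2\alpha$.

Consider the cap of the $q$-th arc, with angle $\alpha_q$. Let $\Gamma$ be the part of the hull of the $q$-th block that lies on the outer side of the base. The vertices of the arc with times outside the block are within distance $Cm$ of an endpoint of the base. So the cap lies within distance $Cm\alpha_q$ of the convex set $\Gamma$, and its area exceeds that of $\Gamma$ by at most $Cbm\alpha_q$.

In the coordinates along $v_q$ and $-v_q^\bot$, the points of the block are $(k|v_q|,\,y_{q,k}/|v_q|)$ moved horizontally by at most $\|W_q\|$. The line of the base stays within $O(1)$ of the horizontal axis over the extent of the block. Comparing horizontal sections, we see that $\Gamma$ has area at most $M(y_q)+2\|W_q\|^2+Cb$.

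The errors above add up to $O(d^2+bm+n)=O(n^{1.25})$. The marks are within distance $Cn^{0.3}$ of those of $S^*$, so $A(\Pi)\le A(\Pi^*)+Cn^{1.3}$, where $\Pi^*$ is the polygon of $S^*$. Thus every trajectory in the class satisfies
\begin{equation}\label{eq: R}
\sum_q\bigl(M(y_q)+2\|W_q\|^2\bigr)\ge R:=\bigl(an^2+xn^{4/3}-A(\Pi^*)-Cn^{1.3}\bigr)_+.
\end{equation}
Each cap of $S^*$ has area $O(b^2)$, hence $R=O(nb)=o(n^2)$.

4. \emph{The probability of a class.} Put $Q:=\sum_qs_q^2\ell_q^3/12$. Let $\theta$ be the largest number in $[0,(\lambda+\eps)/n]$ such that $\theta Q\le R$, and put $R':=R-\theta Q\ge0$. Then
\begin{equation}\label{eq: slack}
\theta R'=(\lambda+\eps)R'/n.
\end{equation}
On each gap between consecutive marked times that is not a block, we use~\eqref{eq: Chernoff} and let $v$ be the minimizing velocity. On the blocks we let $v=v_q$. Denote by $\mathcal C$ the sum of $\ell I(v)$ over all the gaps, where $\ell$ is the length of the gap. Apply the exponential Markov inequality with parameter $\theta$ to~\eqref{eq: R}, and use independence and Lemma~\ref{lem: block} with $\beta=0$. This gives
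\begin{equation}\label{eq: class 0}
\log\P(\text{class})\le-\mathcal C-\theta R+\theta^2Q/2+\Lambda\sum_q\gamma_q\ell_q+Cn^{0.3}.
\end{equation}

We compare the first three terms with the rate function. Let $t\mapsto ng(t/n)$ be the curve that has the velocities $v$ outside the blocks and the velocity
\[
v_q-\theta(\ell_q/2-t)\,\Sigma(v_q)v_q^\bot,\qquad0\le t\le\ell_q,
\]
on the $q$-th block. Since $\theta^3\ell_q^4=O(1)$, Taylor's formula gives
\[
nI_C(g)=\mathcal C+\theta^2Q/2+O(n^{0.3}).
\]
On the $q$-th block this curve is a parabolic arc, which bounds area $\theta s_q^2\ell_q^3/12$ on the outer side of its chord. Its tangents make angles $o(1)$ with the chord. Hence, when these parabolic caps are placed on the corresponding edges of $\Pi^*$, they lie in the outward half-strips over the edges and do not overlap. The resulting figure has area $A(\Pi^*)+\theta Q$ and lies within distance $Cn^{0.3}$ of the hull of $ng$. Therefore,
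\[
n^2A(g)\ge A(\Pi^*)+\theta Q-Cn^{1.3}\ge an^2+xn^{4/3}-R'-Cn^{1.3}.
\]
Since $I_C(g)\ge J(A(g))$, $J'(a)=\lambda$, and $R'=o(n^2)$, this yields
\[
\mathcal C+\theta^2Q/2\ge nJ(a)+\lambda xn^{1/3}-(\lambda+\eps)R'/n-o(n^{1/3}).
\]
The first three terms in~\eqref{eq: class 0} equal $-(\mathcal C+\theta^2Q/2)-\theta R'$. By~\eqref{eq: slack}, we obtain, uniformly over the classes,
\begin{equation}\label{eq: class}
\log\P(\text{class})\le-nJ(a)-\lambda xn^{1/3}+\Lambda\sum_q\gamma_q\ell_q+o(n^{1/3}).
\end{equation}

Finally, let $\mathcal B\subset[0,1]$ be the union of the blocks scaled by $1/n$. For every trajectory in the class,
\begin{equation}\label{eq: gain}
n^{-1/3}\sum_q\gamma_q\ell_q\le(n\theta)^{2/3}\Bigl(\int_{\mathcal B}s(h_n')^{2/3}dt+C\eps\Bigr)\le\lambda^{1/3}\Omega(h_n)+C\eps,
\end{equation}
where we used~\eqref{eq: EL}. We sum~\eqref{eq: class} over the classes and let $n\to\infty$ and then $\eps\to0$.
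\end{proof}

\subsection{The roughness}\label{sec: rough}

\begin{proof}[\bf Proof of Theorem~\ref{thm: rough}.]
We take $x=0$ and keep the notation of Section~\ref{sec: upper}. By Theorem~\ref{thm: main}, Lemma~\ref{lem: good}, and~\eqref{eq: class}, and since $\Lambda>0$, with conditional probability tending to one the trajectory belongs to a class with
\[
\sum_q\gamma_q\ell_q\ge\bigl(\lambda^{1/3}\Omega(a)-\eps\bigr)n^{1/3}.
\]
We consider only such classes. For them,~\eqref{eq: gain} implies that
\begin{equation}\label{eq: efficient}
\Omega(h_n)\ge\Omega(a)-C\eps,\qquad|n\theta-\lambda|\le C\eps,\qquad\sum_q\ell_q\ge(1-C\eps)n.
\end{equation}
This proves the claim on $\Omega(h_n)$.

Consider a block $[i,i+\ell]$ with $\alpha_q\le n^{-0.27}$ and $\|W_q\|\le n^{0.45}$, and omit the index $q$. We claim that
\begin{equation}\label{eq: depth}
\dist(S_{i+k},\partial C_n)=(\hat y_k-y_k)/|v|+O(n^{0.28}),\qquad2m\le k\le\ell-2m.
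\end{equation}
In the coordinates of Step~3, the arc is the graph of a concave piecewise linear function $f$ with slopes $O(n^{-0.27})$. Extend its first and last edges linearly. Then $C_n$ lies below the graph of $f$. The abscissa of $S_{i+k}$ is $k|v|+O(n^{0.45})$, so $y_k/|v|\le f(k|v|)+O(n^{0.18})$. By concavity of $f$, the same bound holds for $\hat y_k$.

This bound on $y_k$ is an equality up to $O(n^{0.18})$ when $S_{i+k}$ is a vertex of the arc, and in particular when $k=0$ or $k=\ell$. Every breakpoint of $f$ is within $Cm$ of $k|v|$ for one of these $k$. Interpolating between them, we get $\hat y_k/|v|\ge f(k|v|)-O(mn^{-0.27})$ for all $k$. So the right-hand side of~\eqref{eq: depth} is the vertical distance from $S_{i+k}$ to the arc. This distance is $O(n^{0.45})$. By~\eqref{eq: angles}, a disc of such radius about $S_{i+k}$ meets $\partial C_n$ only in this arc. Since the slopes of $f$ are $O(n^{-0.27})$, equality~\eqref{eq: depth} follows.

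It suffices to prove the theorem for Lipschitz functions $\varphi$ that are constant outside a compact set and satisfy $\E\varphi(D)=0$. By~\eqref{eq: EL}, we have $\kappa_n=\lambda s(h_n')^2/|h_n'|^3$. So~\eqref{eq: efficient} and~\eqref{eq: depth} give
\[
D_{n,i+k}=(1+O(\eps))\,\gamma^{1/2}(\hat y_k-y_k)/s+o(1).
\]
The blocks with $\alpha_q>n^{-0.27}$ have total length $O(n^{0.97})$. The number of times within $2m$ of the end of a block is $O(n^{0.85})$. For the blocks with $\|W_q\|>n^{0.45}$, we have $\Phi_q/\gamma_q=\ell_q\|\varphi\|$ by definition. Therefore,
\[
\sum_{k=1}^n\varphi(D_{n,k})\le\sum_q\Phi_q/\gamma_q+C\eps n.
\]

Fix $\delta>0$. If $\sum_k\varphi(D_{n,k})\ge2\delta n$ and $\eps$ is small, then $\sum_q\Phi_q/\gamma_q\ge\delta n$. Include this inequality, with a parameter $\beta n^{-2/3}>0$, in the exponential Markov inequality that gave~\eqref{eq: class 0}. Lemma~\ref{lem: block} is now used with $\beta_q:=\beta n^{-2/3}/\gamma_q$, which is $O(\beta)$ by~\eqref{eq: efficient}. This adds $(C\beta^2-\beta\delta)n^{1/3}$ to the right-hand side of~\eqref{eq: class}.

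Choose $\beta$ so small that $C\beta^2\le\beta\delta/2$, and then choose $\eps$ much smaller than $\beta\delta$. Summing over the classes and comparing with Theorem~\ref{thm: main}, we see that the conditional probability of $\sum_k\varphi(D_{n,k})\ge2\delta n$ tends to zero. The same applies to $-\varphi$.
\end{proof}

\subsection{The results in continuous time}

\begin{proof}[\bf Proof of Corollary~\ref{cor: BM}.]
Sample the Brownian motion at integer times. This gives a standard Gaussian walk, for which $J(a)=\pi a$. By scaling and monotonicity, it suffices to estimate $\P(\mathsf A_1\ge n)=\P(\mathsf A_n\ge n^2)$ for integer $n$. The lower bound in~\eqref{eq: BM} follows from $\mathsf A_n\ge A_n$ and~\eqref{eq: radial} with $a=1$.

Let $\Delta$ be the uniform distance on $[0,n]$ between the Brownian motion and the interpolated walk. It is independent of the walk, and $\P(\Delta>r)\le4ne^{-r^2}$. Outside an event of probability $e^{-4n}$ we have $\sum_{k\le n}|X_k|\le Cn$ and $\Delta\le C\sqrt n$, and then $\mathsf A_n\le A_n+Cn\Delta$. The case $\Delta\le n^{0.3}$ is covered by Theorem~\ref{thm: main} with $x<0$ arbitrarily close to $0$. The remaining case has probability at most
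\[
\P(\Delta>n^{0.3})\,\P\Bigl(A_n\ge n^2-Cn^{3/2},\ \sum_{k\le n}|X_k|\le Cn\Bigr)\le4n\exp\bigl(-n^{0.6}-\pi n+C\sqrt n\log n\bigr).
\]
Here we summed over the classes from the proof of Lemma~\ref{lem: good}; each class that contributes has $I_C(g)\ge J(1-Cn^{-1/2})$. This bound is negligible, which proves~\eqref{eq: BM}.

Put $c_0:=(2\pi^2)^{1/3}\Lambda$. By~\eqref{eq: BM}, for any fixed $\delta\ne0$,
\[
\P\bigl(\pi\mathsf A_1\ge z+(c_0+\delta)z^{1/3}+O(1)\bigr)=\exp\bigl(-z-(\delta+o(1))z^{1/3}\bigr),\qquad z\to\infty.
\]
For $\delta>0$, take $t_k:=e^{k/\log k}$ and $z=\log\log t_k$. These probabilities are summable. Since $\mathsf A_t$ increases and $t_{k+1}/t_k=1+O(1/\log k)$, the Borel--Cantelli lemma gives the upper bound in~\eqref{eq: LIL}. For $\delta<0$, take $t_k:=k^k$ and $z=\log\log t_k$. Now the series diverges. The hulls of the pieces of the path over $[t_{k-1},t_k]$ are independent, and their areas are distributed as $t_k(1-O(1/k))\mathsf A_1$. The second Borel--Cantelli lemma gives the lower bound.
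\end{proof}

\section*{Appendix}

\subsection*{First variation of the area}
In the following statement $g,\zeta,r,\tau_i,z_i$ depend on an index, which we omit.

\begin{lemA}
Let $h\in H(a)$ be counterclockwise, and let continuous curves $g$ converge to $h$ uniformly. Then the hull of $g$ eventually has an edge $[g(\tau_0),g(\tau_1)]$ with $\tau_0\to0$ and $\tau_1\to1$.

Let $\bar g=g+\zeta$, where $\zeta$ is continuous, is constant on each side of an interval that shrinks to a point, and satisfies $\|\zeta\|=O(r)$ with $r\to0$. Let $z_0,z_1=O(r)$ be such that the points $g(\tau_i)+z_i$ lie on $\bar g$. Then
\[
A(\bar g)-A(g)\ge\int_0^1\zeta\wedge h'\,dt+\frac12\,h(1)\wedge(z_0+z_1)-o(r).
\]
\end{lemA}

\begin{proof}
The boundary point of the hull of $g$ nearest to $h(1)/2$ is eventually not on $g$. So it lies on an edge with endpoints on $g$. Any limit of these edges is a segment in the boundary of the hull of $h$ that passes through $h(1)/2$ and has endpoints on $h$. This segment is $[0,h(1)]$, which proves the first claim. The same applies to $\bar g$. Denote the outer normals of these two long edges by $\nu$ and $\bar\nu$. Both tend to $h(1)^\bot/|h(1)|$. The hulls are at Hausdorff distance $O(r)$, hence $|\bar\nu-\nu|=O(r)$.

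Let $\Delta$ be the support function of $\bar g$ minus that of $g$, so that $\|\Delta\|=O(r)$. Let $\mathcal S$ and $\bar{\mathcal S}$ be the length measures of the two hulls on the unit circle. By symmetry of the mixed area~\cite[Section~5.1]{Schneider},
\[
A(\bar g)-A(g)=\frac12\int\Delta\,d(\mathcal S+\bar{\mathcal S}).
\]
The measures $\mathcal S$ and $\bar{\mathcal S}$ have atoms of mass $|h(1)|+o(1)$ at $\nu$ and $\bar\nu$ respectively. Their remaining parts converge weakly to the length measure of the arc $h$, which has no atoms. Let $e$ be the outer normal of $h$ at a time $t$ outside a fixed neighbourhood of the shrinking interval. Eventually, uniformly in such $t$, both $g\cdot e$ and $\bar g\cdot e$ attain their maxima near $t$, and so $\Delta(e)=\zeta(t)\cdot e$. Hence the remaining parts contribute $\int_0^1\zeta\wedge h'\,dt+o(r)$.

For the atoms, we clearly have $\Delta(\nu)\ge\max_iz_i\cdot\nu$. A support point $w$ of $g$ in the direction $\bar\nu$ is within $o(1)$ of $g(\tau_i)$ for some $i$, and then
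\[
(w-g(\tau_i))\cdot\bar\nu\le(w-g(\tau_i))\cdot(\bar\nu-\nu)=o(r).
\]
Hence $\Delta(\bar\nu)\ge\min_iz_i\cdot\nu-o(r)$. So the two atoms contribute at least $\frac12h(1)\wedge(z_0+z_1)-o(r)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV}
A.~Akopyan and V.~Vysotsky.
Large deviations of convex hulls of planar random walks and Brownian motions.
{\em Ann. H. Lebesgue}, 4:1163--1201, 2021.

\bibitem{Al}
K.~S. Alexander.
Cube-root boundary fluctuations for droplets in random cluster models.
{\em Comm. Math. Phys.}, 224:733--781, 2001.

\bibitem{Bolt}
E.~Bolthausen.
Laplace approximations for sums of independent random vectors.
{\em Probab. Theory Related Fields}, 72:305--318, 1986.

\bibitem{CHM}
G.~Claussen, A.~K. Hartmann, and S.~N. Majumdar.
Convex hulls of random walks: large-deviation properties.
{\em Phys. Rev. E}, 91:052104, 2015.

\bibitem{CSSW}
W.~Cygan, N.~Sandri\'c, S.~\v{S}ebek, and A.~Wade.
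Iterated-logarithm laws for convex hulls of random walks with drift.
arXiv:2307.10027.

\bibitem{DP}
L.~D'Alimonte and R.~Panis.
Exact cube-root fluctuations in an area-constrained random walk model.
arXiv:2311.12780.

\bibitem{DKS}
R.~Dobrushin, R.~Koteck\'y, and S.~Shlosman.
{\em Wulff construction: a global shape from local interaction}.
American Mathematical Society, Providence, 1992.

\bibitem{EN}
K.-J. Engel and R.~Nagel.
{\em A short course on operator semigroups}.
Springer, New York, 2006.

\bibitem{Gr}
P.~Groeneboom.
The concave majorant of Brownian motion.
{\em Ann. Probab.}, 11:1016--1027, 1983.

\bibitem{Ham}
A.~Hammond.
Phase separation in random cluster models I: uniform upper bounds on local deviation.
{\em Comm. Math. Phys.}, 310:455--509, 2012.

\bibitem{HP}
A.~Hammond and Y.~Peres.
Fluctuation of a planar Brownian loop capturing a large area.
{\em Trans. Amer. Math. Soc.}, 360:6197--6230, 2008.

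\bibitem{Kato}
T.~Kato.
{\em Perturbation theory for linear operators}.
Springer, Berlin, second edition, 1976.

\bibitem{Kh}
D.~Khoshnevisan.
Local asymptotic laws for the Brownian convex hull.
{\em Probab. Theory Related Fields}, 93:377--392, 1992.

\bibitem{Levy}
P.~L\'evy.
Le caract\`ere universel de la courbe du mouvement brownien et la loi du logarithme it\'er\'e.
{\em Rend. Circ. Mat. Palermo (2)}, 4:337--366, 1955.

\bibitem{PR}
J.~Pitman and N.~Ross.
The greatest convex minorant of Brownian motion, meander, and bridge.
{\em Probab. Theory Related Fields}, 153:771--807, 2012.

\bibitem{RS}
A.~R\'enyi and R.~Sulanke.
\"Uber die konvexe H\"ulle von $n$ zuf\"allig gew\"ahlten Punkten.
{\em Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 2:75--84, 1963.

\bibitem{Sa}
A.~I. Sakhanenko.
Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed (in Russian).
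{\em Trudy Inst. Mat. (Novosibirsk)}, 3:4--49, 1984.

\bibitem{Schneider}
R.~Schneider.
{\em Convex bodies: the Brunn--Minkowski theory}.
Cambridge University Press, Cambridge, second edition, 2014.

\bibitem{V}
V.~Vysotsky.
The isoperimetric problem for convex hulls and the large deviations rate functionals of random walks.
arXiv:2306.12359.

\bibitem{WX}
A.~R. Wade and C.~Xu.
Convex hulls of random walks and their scaling limits.
{\em Stochastic Process. Appl.}, 125:4300--4320, 2015.

\end{thebibliography}

\end{document}
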